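\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf E}
\newcommand{\p}{\mathbf P}
\newcommand{\I}[1]{\mathbf 1_{[#1]}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tod}{\stackrel{\mathrm d}{\longrightarrow}}
\newcommand{\toP}{\stackrel{\mathrm p}{\longrightarrow}}
\newcommand{\oP}{o_{\mathrm p}}
\newcommand{\OP}{O_{\mathrm p}}

\title{High degrees in the condensation phase of the Bianconi--Barab\'asi model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the Bianconi--Barab\'asi model, each new vertex sends $m\ge1$ edges to older vertices, chosen with probability proportional to degree times a random fitness. In the condensation phase, a proportion $\omega>0$ of the edges goes to vertices whose fitness approaches the largest possible value. We determine the maximum degree $\Delta_n$ in this phase. If the fitness distribution is regularly varying with index $\alpha>1$ at its upper endpoint, then $\Delta_n$ has order $n/\ln\ln n$, and the degrees on this scale converge to a Poisson process with intensity $m\omega(1-1/\alpha)x^{-2}\,dx$. We also prove that the condensate has a Gamma profile, as conjectured, and find how many vertices carry it.

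Finally, we settle in what sense ``the winner takes all''. For every bounded fitness distribution, $\Delta_n/n\to0$ in probability. Yet under the assumptions above, $\limsup\Delta_n/n=m\omega$ almost surely: infinitely often, one vertex holds nearly the whole condensate.
\end{abstract}

\maketitle

\section{Statement of results}

Fix an integer $m\ge1$ and a probability measure $\mu$ on $(0,1]$ whose support contains $1$. Let $F,F_1,F_2,\ldots$ be independent with law $\mu$, and call $F_v$ the \emph{fitness} of $v$. The \emph{Bianconi--Barab\'asi graphs} $(G_n,\,n\ge1)$ are built recursively. The graph $G_1$ consists of vertex $1$ with $m$ half-edges. To form $G_{n+1}$, vertex $n+1$ sends $m$ edges, one at a time, into $[n]=\{1,\ldots,n\}$. Each edge goes to $v$ with probability proportional to $F_v$ times the current degree of $v$. For $m=1$ the result is a recursive tree. Rescaling the fitnesses does not change the model, so all bounded positive fitnesses are covered. We write $\deg_n(v)$ for the degree of $v$ in $G_n$, and $\Delta_n=\Delta_n^{(1)}\ge\Delta_n^{(2)}\ge\cdots$ for the ranked degrees.

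High degrees are well understood for simpler attachment rules. When parents are chosen uniformly, the maximum degree is close to $\log_2n$ \cite{DL,GS}, and Addario-Berry and Eslava \cite{AE} showed that the near-maximal degrees form a Poisson process, up to lattice effects. Eslava, Lodewijks and Ortgiese \cite{ELO} obtained analogous results when parents are chosen according to fitness alone. When they are chosen according to degree alone, M\'ori \cite{Mori} proved that $\Delta_n/\sqrt n$ converges almost surely.

Combining fitness and degree produces a phase transition. Let
\[
\omega=2-\int\frac{\mu(dx)}{1-x}.
\]
Bianconi and Barab\'asi \cite{BB} predicted that when $\omega>0$, a proportion $\omega$ of the edges attaches to vertices whose fitness tends to $1$. They called this \emph{Bose--Einstein condensation}. It was proved by Borgs, Chayes, Daskalakis and Roch \cite{BCDR}, and for a class of related models by Dereich and Ortgiese \cite{DO}. Except where we say otherwise, we assume that
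\begin{equation}\label{H}
\omega>0,\quad\text{and}\quad x\mapsto\p(1-F\le x)\text{ is regularly varying at $0$ with index }\alpha>1.
\end{equation}
An example is $\p(1-F\le x)=x^\alpha$ with $\alpha>2$, for which $\omega=(\alpha-2)/(\alpha-1)$.

There are two natural guesses for the order of $\Delta_n$. The first treats the degrees as an independent sample from their limiting distribution. This gives the right answer for uniform attachment, and here it suggests $n/(\ln n)^{\alpha+o(1)}$. The second, from the physics literature \cite{BB,GL}, is that the leading vertex holds a positive proportion of the edges: ``the winner takes all''.

The closest earlier work is that of Dereich, Mailler and M\"orters \cite{DMM}, on a class of continuous-time branching processes which includes the case $m=1$. For regularly varying fitness tails they proved a Poisson limit for the largest degrees at time $t$ under a random normalization, and found the limit law of the leader's fitness. They deduced that the leader's share of the edges tends to zero in probability, which refutes the second guess. (See \cite{MMS} for other fitness tails in the absence of condensation.) In the condensation phase these results do not give the order of $\Delta_n$, because the normalization was not compared with the number of vertices. Three problems are left open in \cite{DMM}: the precise growth of the number of vertices, the shape of the condensate, and whether some other bounded fitness distribution lets the winner take all. We solve these three problems for the Bianconi--Barab\'asi model. The simplest form of our main result is the following. Let
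\[
\kappa=m\,\omega\,(1-1/\alpha).
\]

\begin{thm}\label{max}
Assume \eqref{H}. For every $x>0$, as $n\to\infty$,
\[
\p\Big(\Delta_n\le\frac{xn}{\ln\ln n}\Big)\to e^{-\kappa/x}.
\]
\end{thm}

The full version describes all near-maximal degrees, together with the fitnesses and labels of the vertices which attain them. Put
\[
\phi(t)=\E e^{-t(1-F)},\qquad b(t)=\lceil1/\phi(t)\rceil.
\]
Under \eqref{H} we have $b(t)=t^{\alpha+o(1)}$. Let $v_n(j)$ be the vertex with degree $\Delta_n^{(j)}$, breaking ties by label. We write $\mathrm{Gamma}(a)$ for the law with density $y^{a-1}e^{-y}/\Gamma(a)$. Let $S_1<S_2<\cdots$ be the points of a rate one Poisson process on $(0,\infty)$. Let $\gamma_j\sim\mathrm{Gamma}(\alpha)$ and $m\zeta_j\sim\mathrm{Gamma}(m+1)$, for $j\ge1$, be independent of each other and of this process.

\begin{thm}\label{main}
Assume \eqref{H}. As $n\to\infty$, jointly for any finite set of indices $j$,
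\[
\left(\frac{\ln\ln n}{n}\,\Delta_n^{(j)},\ (1-F_{v_n(j)})\ln n,\ \frac{v_n(j)}{b(\ln n)}\right)
\tod\left(\frac{\kappa}{S_j},\ \gamma_j,\ S_j\zeta_je^{-\gamma_j}\right).
\]
\end{thm}

The points $\kappa/S_j$ form a Poisson process with intensity $\kappa x^{-2}dx$, and the case $j=1$ gives Theorem~\ref{max}.

Our next result describes the whole condensate. Let $W_n(x,y)$ be the total degree of the vertices $v\in[n]$ with $1-F_v\le x/\ln n$ and $v\le(\ln n)^y$. When $y=\infty$ the second condition is dropped.

\begin{thm}\label{wave}
Assume \eqref{H}. For $x\in(0,\infty)$ and $y\in[\alpha,\infty]$,
\[
\frac{W_n(x,y)}{mn}\toP\omega\,\Big(1-\Big(\frac\alpha y\Big)^{\alpha-1}\Big)\int_0^x\frac{s^{\alpha-1}e^{-s}}{\Gamma(\alpha)}\,ds.
\]
Moreover, for $y\in(0,\infty)$,
\[
\frac1{mn}\sum_{j\le(\ln n)^y}\Delta_n^{(j)}\toP\omega\,\Big(1-\Big(\frac{\alpha}{\alpha+y}\Big)^{\alpha-1}\Big).
\]
\end{thm}

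So the condensate is shared by polylogarithmically many vertices. The case $y=\infty$ shows that its fitness profile has a Gamma shape, as conjectured in \cite{DM,DMM}. Such a profile was found by Dereich and M\"orters \cite{DM} in Kingman's deterministic model of selection and mutation. Dereich \cite{Dereich} proved a law of large numbers of this kind for a variant of $G_n$ in which the random denominator of the attachment probabilities is replaced by a prescribed deterministic sequence.

The last two results concern the claim that the winner takes all. At a given large time it fails for every $\mu$, with no regularity assumption.

\begin{thm}\label{universal}
For every bounded fitness distribution, $\Delta_n/n\toP0$.
\end{thm}

Along a random sequence of times, however, the claim is correct.

\begin{thm}\label{winner}
Assume \eqref{H}. Almost surely, the set of limit points of $\Delta_n/n$ is $[0,m\omega]$, while $\Delta_n^{(2)}/n\to0$.
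\end{thm}

\begin{rmk}
We do not determine the order of $\Delta_n$ in the boundary cases $\omega=0$ and $\alpha=1$, or for tails which are not regularly varying. There we prove only Theorem~\ref{universal}.
\end{rmk}

The main new ingredient is an almost sure asymptotic equation which expresses the birth time of vertex $n$ through the birth times of much older vertices. Like \cite{DMM}, we use an embedding in continuous time. The idea goes back to Athreya and Karlin \cite{AK}; see \cite{BaBh} for its use with several edges per vertex. We need no limit theory for branching processes, which is why all $m\ge1$ can be treated together.

\section{Outline}\label{outline}

In the continuous-time model, vertex $v$ is born at time $\sigma_v$, and its degree then grows as a Yule process of rate $F_v$. At a much later time $t$ this degree is about $m\xi_ve^{F_v(t-\sigma_v)}$, where the $\xi_v$ are i.i.d.\ with mean one. Let $N(t)$ be the number of vertices at time $t$. Write $\eps=1-F$ and $\eps_v=1-F_v$, and define
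\[
a_v=e^{-\sigma_v},\qquad q_v(t)=a_v\xi_ve^{-t\eps_v},\qquad Q(t)=\sum_{v\ge1}q_v(t).
\]

In the condensation phase $e^{-t}N(t)$ tends to zero, and $N(t)$ is typically much smaller than its mean. We therefore compare $N(t)$ with the random function $Q$ instead of with a deterministic one.

\begin{prop}\label{core}
Assume \eqref{H}. The following hold almost surely as $t,n\to\infty$.
\begin{enumerate}
\item[(a)] We have $Q(t)=t^{-\alpha+o(1)}$ and $0\le-Q'(t)/Q(t)=o(t^{-1}\ln t)$. Also,
\[
\sum_{v:\,\sigma_v>\sqrt t}q_v(t)=o(Q(t)).
\]
\item[(b)] We have $e^{-t}N(t)\sim Q(t)/\omega$ and $na_n\sim Q(\ln n)/\omega$.
\item[(c)] For every fixed $K$, uniformly in $v\in[n]$,
\[
\frac{\deg_n(v)}{mn}=(\omega+o(1))\frac{q_v(\ln n)}{Q(\ln n)}+O\big((\ln n)^{-K}\big).
\]
\end{enumerate}
\end{prop}

By (c), it remains to compare the largest terms of $Q(t)$ with their sum. The largest terms have labels of order $b(t)$ and size of order $a_{b(t)}$. The sum exceeds them by a factor of order $\ln t$, and at $t=\ln n$ this is the $\ln\ln n$ of Theorem~\ref{max}.

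\begin{prop}\label{scale}
Assume \eqref{H}. As $t\to\infty$,
\[
\frac{Q(t)}{a_{b(t)}\ln t}\toP\frac{\alpha}{\alpha-1}.
\]
\end{prop}

To prove this we use the relation $na_n\sim Q(\ln n)/\omega$ twice. Together with the rough bounds in (a), it shows that $(a_n)$ is regularly varying. That is enough for a law of large numbers for $Q(t)$, which in turn shows that $Q$ is regularly varying in probability. Substituting this back into the relation identifies the constant.

Section~\ref{model} constructs the continuous-time model and gives two estimates on birth times which hold for every $\mu$. Section~\ref{renewal} derives a renewal equation for $N(t)$. Propositions~\ref{core} and~\ref{scale} are proved in Sections~\ref{proofcore} and~\ref{proofscale}, and the theorems in Section~\ref{proofs}. Throughout, $c$ and $C$ are positive constants whose values may change, and $\oP$, $\OP$ denote bounds in probability.

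\section{The Bianconi--Barab\'asi model and Yule processes}\label{model}

In this section $\mu$ is arbitrary. Let $Y_1,Y_2,\ldots$ be independent Yule processes, independent of the fitnesses: $Y_v(0)=m$, and $Y_v$ jumps from $j$ to $j+1$ at rate $j$. We call $(F_v,Y_v)$ the \emph{mark} of $v$.

It is classical that $M_v(s)=e^{-s}Y_v(s)/m$ is a martingale with mean $1$ and variance $(1-e^{-s})/m$, that it is bounded in every $L^p$, and that its limit $\xi_v$ satisfies $m\xi_v\sim\mathrm{Gamma}(m)$. Let $\xi_v^+=\sup_sM_v(s)$ and $\xi_v^-=\inf_sM_v(s)$. Then $0<\xi_v^-\le1$. By Doob's inequality $\xi_v^+$ has all moments, and
\begin{equation}\label{doob}
\E\sup_{x\ge s}|M_v(x)-\xi_v|=O(e^{-s/2}).
\end{equation}

Set $\sigma_1=0$. Given $\sigma_v$, let $D_v(t)=Y_v(F_v(t-\sigma_v))$ for $t\ge\sigma_v$, and $D_v(t)=0$ for $t<\sigma_v$. Define recursively
\[
\sigma_{n+1}=\inf\Big\{t\ge\sigma_n:\ \sum_{v\le n}(D_v(t)-m)\ge mn\Big\},
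\]
and let $N(t)=|\{v:\sigma_v\le t\}|$. Thus a vertex is born after every $m$ jumps. Each jump belongs to $v$ with probability proportional to $F_vD_v$. We may therefore take $\deg_n(v)=D_v(\sigma_n)$, simultaneously for all $v\le n$.

The number $J(t)$ of jumps up to time $t$ satisfies $N(t)=1+\lfloor J(t)/m\rfloor$. Hence
\begin{equation}\label{total}
\frac1m\sum_vD_v(t)=2N(t)-\rho(t),\qquad\text{where }0<\rho(t)\le1.
\end{equation}
The process $m+J$ jumps at rate at most $2(m+J)$. So there is no explosion, and $\E N(t)\le e^{2t}$.

Let $\cF_n$ be the $\sigma$-field generated by the marks of $1,\ldots,n$, including the entire future of their Yule processes. We will repeatedly use that \emph{$\sigma_v$ is $\cF_{v-1}$-measurable, while the mark of $v$ is independent of $\cF_{v-1}$.}

The proof of the first lemma adapts the bootstrap argument of Dereich and Ortgiese \cite{DO}.

\begin{lem}\label{growth}
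Almost surely, for every $\eta>0$ there is $i_0$ such that
\[
\sigma_j-\sigma_i\le(1+\eta)\ln(j/i)+\eta\qquad\text{for all }j\ge i\ge i_0.
\]
Moreover, almost surely $\deg_n(v)=o(n)$ for every fixed $v$.
\end{lem}

\begin{proof}
Let $\theta_n=(mn)^{-1}\sum_{v\le n}F_v\deg_n(v)$ and $\theta_*=\liminf\theta_n$. Then $\E F\le\theta_*\le2$ almost surely. Between $\sigma_n$ and $\sigma_{n+1}$ the total jump rate is at least $mn\theta_n$. So $\sigma_{n+1}-\sigma_n\le E_n/(n\theta_n)$, where the $E_n$ are independent averages of $m$ standard exponential variables. The series $\sum(E_n-1)/n$ converges almost surely. It follows that for $0<\theta<\theta_*$,
\begin{equation}\label{theta}
\sigma_j-\sigma_i\le\theta^{-1}\ln(j/i)+o(1)\qquad\text{as }i\to\infty,\text{ uniformly in }j\ge i.
\end{equation}

We claim that almost surely, for all rationals $0<x<\theta<\theta_*$,
\begin{equation}\label{unfit}
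\limsup_n\frac1{mn}\sum_{v\le n}(x-F_v)^+\deg_n(v)\le\int_{(0,x)}\frac{\theta(x-f)}{\theta-f}\,\mu(df).
\end{equation}
By \eqref{theta}, any fixed vertex contributes $O(n^{x/\theta-1})$ to the average on the left. Fix a rational $h>0$, and place $v$ in group $l\ge0$ if $ne^{-(l+1)h}<v\le ne^{-lh}$. After discarding a finite set of vertices not depending on $n$, we have $\deg_n(v)\le Y_v(F_v(l+2)h/\theta)$ throughout group $l$. By the strong law, the upper limit of the contribution of this group is at most
\[
e^{-lh}(1-e^{-h})\,\E\big[(x-F)^+e^{F(l+2)h/\theta}\big].
\]
Since $\sup_rr^{-1}\sum_{v\le r}\xi_v^+<\infty$, the contribution is also $O(e^{-lh(1-x/\theta)})$ uniformly in $n$ and $l$. We may therefore sum over $l$. Letting $h\to0$ gives \eqref{unfit}.

The right side of \eqref{unfit} is at most $\theta_*\mu((0,\theta_*))$. The degrees sum to $m(2n-1)$, and $F_v\ge x-(x-F_v)^+$. Hence $\theta_*\ge2x-\theta_*\mu((0,\theta_*))$. Letting $x\uparrow\theta_*$, we find that $\mu((0,\theta_*))=1$.

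Thus $\theta_*\ge1$, and \eqref{theta} gives the first assertion. If $\mu$ has an atom at $1$ then $\theta_*>1$. So in all cases $F_v<\theta_*$ for every $v$, and $\deg_n(v)\le n^{F_v/\theta_*+o(1)}=o(n)$.
\end{proof}

The second lemma says that $\sigma_n$ has bounded fluctuations. It follows an idea of Dekking and Host \cite{DH} for branching random walks, and is needed only for Theorem~\ref{universal}.

\begin{lem}\label{tight}
For every $\eta\in(0,1/2)$ there are deterministic numbers $C_\eta$ and $(s_n,\,n\ge1)$ such that $\p(s_n\le\sigma_n\le s_n+C_\eta)\ge1-2\eta$ for all $n$.
\end{lem}

\begin{proof}
Take two independent copies of the process, with birth times $(\sigma_n')$ and $(\sigma_n'')$. List all their vertices in order of birth, at times $0=\tau_1=\tau_2\le\tau_3\le\cdots$. The marks already listed determine which copy supplies the next vertex, so the listed marks are i.i.d. Build a third copy by giving the $j$th listed mark to vertex $j+1$, and an independent mark to vertex $1$. Let $\tau$ be the time at which this vertex $1$ makes its $2m$th jump.

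We show by induction that $\sigma_{j+1}\le\tau+\tau_j$ in the third copy. This is clear for $j\le2$. For $j\ge3$, the first $j-1$ listed vertices have made at least $m(j-2)$ jumps by time $\tau_j$. By the inductive hypothesis, their counterparts in the third copy are at least as old at time $\tau+\tau_j$. Together with vertex $1$ they have then made at least $mj$ jumps, as required.

It follows that $\sigma_n\le\tau+\min(\sigma_n',\sigma_n'')$. So $p_n(t)=\p(\sigma_n>t)$ satisfies
\[
p_n(t+c)\le\p(\tau>c)+p_n(t)^2.
\]
Choose $c$ with $\p(\tau>c)\le\eta(1-\eta)/2$. Then $p_n(t+c)\le p_n(t)-\eta(1-\eta)/2$ whenever $p_n(t)\in[\eta,1-\eta]$. The lemma follows with $s_n=\inf\{t:p_n(t)\le1-\eta\}$ and $C_\eta=c\lceil2/(\eta(1-\eta))\rceil$.
\end{proof}

\section{The number of vertices: A defective renewal equation}\label{renewal}

From here until the proof of Theorem~\ref{universal}, we assume \eqref{H}. We use two standard facts about a function $h$ which is regularly varying at infinity with index $\beta$ \cite[Theorems 1.5.2 and 1.5.6]{BGT}. First, $h(cx)/h(x)\to c^\beta$ locally uniformly in $c>0$. Second, Potter's bound holds: for each $\delta>0$ and all large $x,y$,
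\[
h(y)/h(x)\le2\max\{(y/x)^{\beta-\delta},(y/x)^{\beta+\delta}\}.
\]

Let $\nu(dy)=y^{\alpha-1}dy/\Gamma(\alpha)$. Suppose that $g$ is piecewise continuous and $0\le g(y)\le Cy^{-\beta}e^{-cy}$, with $0\le\beta<\alpha$. Then
\begin{equation}\label{karamata}
\phi(t)\sim\Gamma(\alpha+1)\,\p(t\eps\le1)=t^{-\alpha+o(1)},\qquad\frac{\E g(t\eps)}{\phi(t)}\to\int g\,d\nu.
\end{equation}
Indeed, $\p(t\eps\le y)/\p(t\eps\le1)\to y^\alpha$. By Potter's bound this ratio is $O(y^{(\alpha+\beta)/2})$ for $y\le1$ and $O(y^{\alpha+1})$ for $y\ge1$, uniformly in large $t$. So very small and very large values of $t\eps$ contribute negligibly, and $\E g(t\eps)/\p(t\eps\le1)\to\int g(y)\alpha y^{\alpha-1}dy$. Both statements follow.

Put $w(t)=e^{-t}N(t)$ and $Z_v(t)=e^{-t}D_v(t)/m$. For $t\ge\sigma_v$,
\begin{equation}\label{Z}
Z_v(t)=a_ve^{-\eps_v(t-\sigma_v)}M_v(F_v(t-\sigma_v))\le a_v\xi_v^+.
\end{equation}
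The conditional mean of $Z_v(t)$ given $\cF_{v-1}$ is therefore
\[
\bar Z_v(t)=a_v\phi(t-\sigma_v)\I{\sigma_v\le t}.
\]
Let $k(t)=\E[Fe^{-t\eps}]$ and $u=\sum_{j\ge1}k^{*j}$, where $*$ denotes convolution on $[0,\infty)$. Since $\int_0^\infty k=\E[F/\eps]=1-\omega$, we have
\begin{equation}\label{u}
1+\int_0^\infty u=\frac1\omega,\qquad u(t)\le t^{-\alpha+o(1)}.
\end{equation}
To see the second statement, note that $k$ is decreasing and that one of any $j$ numbers summing to $t$ is at least $t/j$. So $k^{*j}(t)\le j(1-\omega)^{j-1}k(t/j)$. For any $0<\beta<\alpha$ we have $k(t/j)\le\phi(t/j)\le C(j/t)^\beta$, and we may sum over $j$.

We now separate the vertices born by a deterministic time $s$ from the others, and replace each of the others by its conditional mean. Define
\begin{gather*}
w_s(t)=e^{-t}(N(t)-N(s))^+,\qquad f_s=w_s-k*w_s,\\
H_s(t)=\sum_{v:\,\sigma_v\le s}Z_v(t),\qquad\cE_s(t)=\sum_{v:\,\sigma_v>s}\big(Z_v(t)-\bar Z_v(t)\big).
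\end{gather*}
We allow $s<0$, in which case $N(s)=0$ and $w_s=w$.

\begin{lem}\label{identity}
We have $w_s=f_s+u*f_s$. For $t\ge\max(s,0)$,
\[
f_s(t)=H_s(t)+\cE_s(t)+e^{-t}(\rho(t)-2N(s)).
\]
\end{lem}

\begin{proof}
The first identity follows from $u=k+u*k$. Next, $e^t\phi(t)=\E e^{Ft}=1+\int_0^te^xk(x)\,dx$. So for $t\ge\sigma_v$,
\[
\bar Z_v(t)=e^{-t}+\int_0^{t-\sigma_v}k(x)e^{-(t-x)}\,dx.
\]
Summing over the vertices born after time $s$ gives $w_s(t)+(k*w_s)(t)$. Hence
\[
\sum_vZ_v(t)=H_s(t)+\cE_s(t)+w_s(t)+(k*w_s)(t).
\]
By \eqref{total}, the left side equals $2w_s(t)+e^{-t}(2N(s)-\rho(t))$.
\end{proof}

\begin{lem}\label{moments}
We have $\E\sum_va_v<\infty$. As $s\to\infty$,
\[
\E\int_0^\infty w_s=\E\sum_{v:\,\sigma_v>s}a_v\le s^{1-\alpha+o(1)}
\]
and
\[
\sup_t\E\,\cE_s(t)^2\le\E\sum_{v:\,\sigma_v>s}(a_v\xi_v^+)^2=O(e^{-s}).
\]
\end{lem}

\begin{proof}
The terms of $\cE_s(t)$ are martingale differences for $(\cF_v)$, and their $L^1$ norms are summable because $\E N(t)<\infty$. So $\E\,\cE_s(t)=0$. Taking $s<0$ in Lemma~\ref{identity} and using \eqref{u}, we get
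\[
\E w(t)\le e^{-t}+\int_0^tu(x)e^{-(t-x)}\,dx\le t^{-\alpha+o(1)}.
\]
Since $a_v=\int_{\sigma_v}^\infty e^{-t}dt$, we have $\sum_va_v=\int_0^\infty w$. Likewise, for $s\ge0$,
\[
\sum_{v:\,\sigma_v>s}a_v=\int_0^\infty w_s\le\int_s^\infty w.
\]
This proves the first two claims. The last follows from the orthogonality of martingale differences, from \eqref{Z}, and from the bound $a_v^2\le e^{-s}a_v$ for $\sigma_v>s$.
\end{proof}

\section{Proof of Proposition~\ref{core}}\label{proofcore}

In this section $T$ runs through the powers of two. By Markov's inequality and the Borel--Cantelli lemma, any nonnegative random variables $X_T$ satisfy
\begin{equation}\label{BC}
X_T\le(\ln T)^2\,\E X_T\qquad\text{for all large }T,\text{ almost surely}.
\end{equation}
Call a vertex \emph{old} if $\sigma_v\le\sqrt T$, and \emph{young} otherwise. Call a quantity \emph{negligible} if it is almost surely $O(T^{-\alpha-c})$ for some $c>0$.

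\begin{proof}[Proof of part (a)]
By Lemma~\ref{moments}, $\E Q(t)=\phi(t)\,\E\sum_va_v=O(\phi(t))$. As $Q$ is decreasing, \eqref{BC} gives $Q(t)\le t^{-\alpha+o(1)}$.

For the lower bound, fix $\eta>0$. The probability that no $v\le T^{\alpha+\eta}$ has both $T\eps_v\le1$ and $\xi_v\ge1$ is at most $\exp(-T^{\eta+o(1)})$. So almost surely such a vertex exists for every large $T$. Lemma~\ref{growth} gives $a_v\ge v^{-1-o(1)}$, and hence $Q(T)\ge T^{-\alpha-\eta-o(1)}$. Thus $Q(t)=t^{-\alpha+o(1)}$. In particular, negligible quantities are $o(Q(t))$ uniformly for $t\in[T/2,2T]$.

A positive combination of exponentials is log-convex, so
\[
0\le-\frac{Q'(t)}{Q(t)}\le\frac2t\ln\frac{Q(t/2)}{Q(t)}=o\Big(\frac{\ln t}t\Big).
\]
Finally, Lemma~\ref{moments} gives
\begin{equation}\label{young}
\E\sum_{v\text{ young}}q_v(T/2)\le\phi(T/2)\,T^{(1-\alpha)/2+o(1)}.
\end{equation}
By \eqref{BC} this sum is negligible. Choosing $T\le t<2T$ gives the last assertion of (a).
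\end{proof}

The next lemma compares the actual degrees with the terms of $Q$.

\begin{lem}\label{compare}
There are random variables $e_v(T)\ge0$ such that, for large $T$, all $v$, and all $t,t'\in[T/2,2T]$ with $|t-t'|\le\sqrt T$,
\[
|Z_v(t)-q_v(t')|\le3T^{-1/4}q_v(t')+e_v(T).
\]
Almost surely, $\sum_{v\text{ old}}e_v(T)+\sup_{v\text{ young}}e_v(T)=O(T^{-K})$ for every $K$.
\end{lem}

\begin{proof}
For young $v$ take $e_v(T)=a_v\xi_v^+$. This bounds both $Z_v(t)$ and $q_v(t')$. The supremum over young vertices is controlled by Lemma~\ref{moments} and \eqref{BC}. For old $v$ take
\[
e_v(T)=a_v\xi_v^+e^{-T^{1/4}/4}+2a_v\sup_{x\ge T/4}|M_v(x)-\xi_v|.
\]
If $\eps_v>T^{-3/4}$, the first term bounds both $Z_v(t)$ and $q_v(t')$. If $\eps_v\le T^{-3/4}$, write
\[
Z_v(t)=a_ve^{-t'\eps_v}\cdot e^{\eps_v(\sigma_v+t'-t)}\cdot M_v(F_v(t-\sigma_v)).
\]
The middle factor is within $3T^{-1/4}$ of $1$, and $F_v(t-\sigma_v)\ge T/4$. The stated inequality follows. By \eqref{doob}, $\E\sum_{v\text{ old}}e_v(T)=O(e^{-T^{1/4}/4})$, and \eqref{BC} completes the proof.
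\end{proof}

\begin{proof}[Proof of parts (b) and (c)]
Take $s=\sqrt T$. By Lemma~\ref{compare} and \eqref{young},
\begin{equation}\label{HQ}
H_s(t)=(1+o(1))Q(t)\qquad\text{uniformly for }t\in[T/2,2T].
\end{equation}
For $t\in[T,2T]$, Lemma~\ref{identity} gives
\begin{equation}\label{split}
w_s(t)=f_s(t)+\int_0^{T/2}u(x)f_s(t-x)\,dx+\int_{T/2}^tu(x)f_s(t-x)\,dx.
\end{equation}
From the definition of $f_s$ we have $\int_0^\infty|f_s|\le2\int_0^\infty w_s$. By Lemma~\ref{moments} and \eqref{BC}, this is at most $T^{(1-\alpha)/2+o(1)}$. So by \eqref{u} the last term of \eqref{split} is negligible.

In the first two terms, substitute the three-term formula for $f_s$ from Lemma~\ref{identity}. The contribution of the term involving $\rho$ and $N(s)$ is $O(e^{-T/2}N(\sqrt T))$. This is negligible, since $\E N(\sqrt T)\le e^{2\sqrt T}$. For each fixed $t$, the contribution of $\cE_s$ has $L^2$ norm $O(e^{-\sqrt T/2})$, by Lemma~\ref{moments} and Minkowski's inequality. By \eqref{BC} it is negligible simultaneously for all $t$ in the grid $[T,2T]\cap T^{-1}\mathbb Z$. By \eqref{HQ}, the contribution of $H_s$ is
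\[
(1+o(1))\Big(Q(t)+\int_0^{T/2}u(x)Q(t-x)\,dx\Big).
\]
For $x\le\sqrt T$, part (a) gives $Q(t-x)\sim Q(t)$ uniformly. The range $x>\sqrt T$ contributes at most $Q(T/2)\int_{\sqrt T}^\infty u$, which is negligible. By \eqref{u}, the last display is therefore $(1+o(1))Q(t)/\omega$.

The difference $w(t)-w_s(t)=e^{-t}N(s)$ is negligible too, so $w(t)\sim Q(t)/\omega$ along the grid. This extends to all $t$ because $N$ is increasing and the mesh tends to zero.

Since $N(\sigma_n)=n$, we deduce that
\begin{equation}\label{sigma}
\sigma_n=\ln n+(\alpha+o(1))\ln\ln n.
\end{equation}
Part (a) now gives $Q(\sigma_n)\sim Q(\ln n)$. Hence $na_n=w(\sigma_n)\sim Q(\ln n)/\omega$, which proves (b).

For (c), note that $\deg_n(v)/(mn)=Z_v(\sigma_n)/(na_n)$. Choose $T\le\sigma_n<2T$ and apply Lemma~\ref{compare} with $t=\sigma_n$ and $t'=\ln n$, as \eqref{sigma} allows. The claim follows from (a) and (b).
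\end{proof}

The same formula for $\deg_n(v)$, together with \eqref{Z} and $\omega<1$, gives a cruder bound. Almost surely, for all large $n$,
\begin{equation}\label{crude}
\frac{\deg_n(v)}{mn}\le\frac{a_v\xi_v^+}{Q(\ln n)}\qquad\text{for all }v\in[n].
\end{equation}

\section{Proof of Proposition~\ref{scale}}\label{proofscale}

Fix $p\in(1,\min(\alpha,2))$ and $\delta\in(0,1/10)$ with $p(1-\delta)>1$. Let
\[
\psi(x)=2\max\{x^{-1-\delta},x^{-1+\delta}\},\qquad A_n=\sum_{v>n}a_v,\qquad L_n=\frac{A_n}{na_n}.
\]
By Proposition~\ref{core}(a), the function $Q(\ln x)$ is almost surely slowly varying. So by part (b), the sequence $(a_n)$ is regularly varying with index $-1$. Potter's bound shows that almost surely, for all large integers $b$,
\begin{equation}\label{potter}
a_v/a_b\le\psi(v/b)\qquad\text{for all }v\ge1.
\end{equation}
The finitely many small $v$ are covered because $a_v\le1$ and $1/a_b=b^{1+o(1)}$. Summing the relation in Proposition~\ref{core}(b) gives, almost surely,
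\begin{equation}\label{A}
A_n\sim\frac1\omega\int_{\ln n}^\infty Q,\qquad L_n\sim\frac1{Q(\ln n)}\int_{\ln n}^\infty Q.
\end{equation}
Log-convexity implies $Q(t+x)\ge Q(t)\exp(xQ'(t)/Q(t))$. With Proposition~\ref{core}(a), this shows that almost surely
\begin{equation}\label{Llower}
L_n\ge\ln n/\ln\ln n\qquad\text{for all large }n.
\end{equation}

Call $g$ \emph{admissible} if it is piecewise continuous and $0\le g(y)\le Cy^{-1}e^{-cy}$. For such $g$ and integers $r\ge b\ge1$, define
\begin{align*}
V_b(t)&=\sum_{v\le b}\psi(v/b)\,\xi_vg(t\eps_v),\\
R_{b,r}(t)&=\sum_{v>r}\min\{a_v/a_b,\psi(v/b)\}\big(\xi_vg(t\eps_v)-\E g(t\eps)\big).
\end{align*}
Whenever \eqref{potter} holds,
\begin{equation}\label{decomp}
\sum_{v\le b}a_v\xi_vg(t\eps_v)\le a_bV_b(t),\qquad\sum_{v>r}a_v\xi_vg(t\eps_v)=A_r\,\E g(t\eps)+a_bR_{b,r}(t).
\end{equation}

\begin{lem}\label{errors}
For admissible $g$ there is $C$ such that, for all large $t$ and all $r\ge b\ge1$,
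\[
\E\,V_b(t)^{1/2}\le Cb\phi(t),\qquad\E\big[|R_{b,r}(t)|^p\,\big|\,\cF_b\big]\le Cb\phi(t).
\]
If $g$ is bounded, the second bound also holds with $2$ in place of $p$.
\end{lem}

\begin{proof}
The square root is subadditive, and $\sum_{v\le b}\psi(v/b)^{1/2}=O(b)$. So the first bound follows from \eqref{karamata} applied to $g^{1/2}$.

The terms of $R_{b,r}(t)$ are martingale differences. The inequality of von Bahr and Esseen \cite{vBE} states that martingale differences satisfy $\E|\sum X_v|^p\le2\sum\E|X_v|^p$ for $1\le p\le2$. Apply it conditionally on $\cF_b$. Since $\sum_{v>b}\psi(v/b)^p=O(b)$, the second bound follows from \eqref{karamata} applied to $g^p$. If $g$ is bounded, then \eqref{karamata} applies to $g^2$ as well.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{scale}]
Let $b=b(t)$, so that $b\phi(t)\to1$. By Lemma~\ref{errors}, $V_b(t)$ and $R_{b,r}(t)$ are $\OP(1)$ for any deterministic $r=r(t)\ge b$. On the other hand $\phi(t)A_b\sim a_bL_b$, and $L_b\to\infty$ by \eqref{Llower}. So \eqref{decomp} with $g(y)=e^{-y}$ and $r=b$ gives
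\begin{equation}\label{QL}
Q(t)=(1+\oP(1))\,\phi(t)A_b=(1+\oP(1))\,a_bL_b.
\end{equation}
For a general admissible $g$, \eqref{decomp} and \eqref{karamata} then give
\begin{equation}\label{LLN}
\begin{aligned}
\frac1{Q(t)}\sum_{v\ge1}a_v\xi_vg(t\eps_v)&\toP\int g\,d\nu,\\
\frac1{Q(t)}\sum_{v>r}a_v\xi_vg(t\eps_v)&=\frac{A_r}{A_b}\int g\,d\nu+\oP(1).
\end{aligned}
\end{equation}
Fix $x>0$ and take $g(y)=e^{-xy}/y$. The first statement in \eqref{LLN} becomes
\begin{equation}\label{intQ}
\frac1{tQ(t)}\int_{xt}^\infty Q\toP\frac{x^{1-\alpha}}{\alpha-1}.
\end{equation}
Use this with $x=1$ and $t=\ln n$ in \eqref{A}. We obtain
\begin{equation}\label{L}
\frac{L_n}{\ln n}\toP\frac1{\alpha-1}.
\end{equation}
Since $\ln b(t)\sim\alpha\ln t$, substituting \eqref{L} into \eqref{QL} proves the proposition.
\end{proof}

\begin{rmk}
These estimates answer the question in \cite{DMM} on the growth of the process. By Proposition~\ref{core}, $N(t)=e^tt^{-\alpha+o(1)}$ almost surely. By \eqref{A} and \eqref{QL}, more precisely, $N(t)=e^t\phi(t)(\ln t)^{1-\alpha+\oP(1)}$.
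\end{rmk}

\section{Proofs of the main theorems}\label{proofs}

Write $X_v(t)=\xi_ve^{-t\eps_v}$. These variables are i.i.d.\ in $v$, and for every fixed $\beta>0$,
\begin{equation}\label{Xmom}
\E X_v(t)^\beta=\E[\xi_1^\beta]\,\phi(\beta t)=O(1/b(t)).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $t=\ln n$, $b=b(t)$ and $z_v=q_v(t)/a_b$. By Propositions~\ref{core}(c) and~\ref{scale}, uniformly in $v\in[n]$,
\begin{equation}\label{degz}
\frac{\ln\ln n}n\deg_n(v)=(\kappa+\oP(1))z_v+\oP(1).
\end{equation}
By \eqref{karamata}, $b\,\p(t\eps\le y)\to\nu([0,y])$. So the point process of the independent triples $(v/b,t\eps_v,\xi_v)$ converges, on compact subsets of $(0,\infty)\times[0,\infty)^2$, to a Poisson process with intensity $dx\,\nu(dy)\,\p(\xi_1\in ds)$. On such sets $z_v=(1+o(1))(b/v)X_v(t)$ uniformly, by the regular variation of $(a_n)$.

We next check that, for fixed $z>0$, the triples with $z_v>z$ do not escape from compact sets. By \eqref{potter}, it suffices to consider the vertices with $\psi(v/b)X_v(t)>z$. By \eqref{Xmom} and Markov's inequality, the expected number of these outside $[\eta b,b/\eta]$ is at most
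\[
\frac Cb\sum_{v<\eta b}\psi(v/b)^{1/2}+\frac Cb\sum_{v>b/\eta}\psi(v/b)^2=O(\eta^{1/3}).
\]
The expected number inside $[\eta b,b/\eta]$ with $\max(t\eps_v,\xi_v)>K$ is at most
\[
\frac{b\,\psi(\eta)}{\eta z}\,\E\big[X_1(t)\I{\max(t\eps_1,\xi_1)>K}\big].
\]
By \eqref{karamata}, this tends to zero as $n\to\infty$ and then $K\to\infty$.

Consequently the points $(z_v,t\eps_v,v/b)$ with $z_v>z$ converge in distribution to the corresponding points of the image of the Poisson process under $(x,y,s)\mapsto(se^{-y}/x,y,x)$. In the coordinates $(S,y,s)$, where $S=xe^y/s$, the intensity is
\[
dS\cdot e^{-y}\nu(dy)\cdot s\,\p(\xi_1\in ds).
\]
The last two factors are the laws of $\gamma_1$ and $\zeta_1$. So the image consists of the points $(1/S_j,\gamma_j,S_j\zeta_je^{-\gamma_j})$. Their first coordinates are distinct and positive, and $z>0$ was arbitrary. The theorem now follows from \eqref{degz}.
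\end{proof}

\begin{proof}[Proof of Theorem~\ref{wave}]
Again let $t=\ln n$ and $b=b(t)$. First suppose that $\alpha<y<\infty$, and let $r=\lfloor t^y\rfloor$. Then $\ln r/\ln b\to y/\alpha$. By \eqref{A}, by \eqref{intQ} at time $\ln b$, and by monotonicity,
\[
A_r/A_b\toP(\alpha/y)^{\alpha-1}.
\]
Sum Proposition~\ref{core}(c), with $K>y$, over the vertices counted by $W_n(x,y)$. Applying \eqref{LLN} with $g(s)=e^{-s}\I{s\le x}$ gives the stated limit. The case $y=\alpha$ follows by monotonicity.

For the case $y=\infty$, \eqref{crude} gives, for finite $y>\alpha$ and $r$ as above,
\[
\frac{W_n(x,\infty)-W_n(x,y)}{mn}\le\frac1{Q(t)}\sum_{v>r}a_v\xi_v^+\I{t\eps_v\le x}.
\]
The decomposition \eqref{decomp} and Lemma~\ref{errors} remain valid with $\xi_v^+/\E\xi_1^+$ in place of $\xi_v$. So the right side converges in probability to $\E[\xi_1^+]\,\nu([0,x])(\alpha/y)^{\alpha-1}$. This tends to zero as $y\to\infty$, which completes the proof of the first assertion.

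For the second assertion, fix $\eta\in(0,y)$. The expected number of vertices counted by $W_n(x,\alpha+y-\eta)$ is $t^{y-\eta+o(1)}$. So with probability tending to one,
\[
\sum_{j\le t^y}\Delta_n^{(j)}\ge W_n(x,\alpha+y-\eta).
\]
Letting $x\to\infty$ and $\eta\to0$ gives the lower bound.

For the upper bound, note that $a_v\xi_v^+=v^{-1+o(1)}$ almost surely. By \eqref{crude}, any $\lfloor t^y\rfloor$ vertices with labels above $t^{\alpha+y+\eta}$ have total degree at most $nt^{-\eta+o(1)}$. By the first paragraph with $g(s)=e^{-s}$, the vertices with labels at most $t^{\alpha+y+\eta}$ have total degree
\[
mn\omega\Big(1-\Big(\frac\alpha{\alpha+y+\eta}\Big)^{\alpha-1}+\oP(1)\Big).
\]
Now let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{winner}]
Throughout this proof $g(y)=e^{-y}$. Theorem~\ref{max} gives $\liminf\Delta_n/n=0$, and Proposition~\ref{core}(c) gives $\limsup\Delta_n/n\le m\omega$. The increments of $\Delta_n/n$ tend to zero. For the first assertion it therefore suffices to show that $\limsup\Delta_n/n\ge m\omega$.

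We begin by approximating $A_i$ by the $\cF_{i-1}$-measurable variable
\[
\tilde A_i=\frac1\omega\int_{\ln i}^\infty\sum_{v<i}q_v(s)\,ds.
\]
For large $i$ and $\ln i\le s\le(\ln i)^{3/2}$, every $v\ge i$ has $\sigma_v>\sqrt s$, by \eqref{sigma}. By Proposition~\ref{core}(a), the integrand is $(1+o(1))Q(s)$ on this range, and this range carries all but a vanishing proportion of $\int_{\ln i}^\infty Q$. So \eqref{A} gives $\tilde A_i\sim A_i$ almost surely.

Fix $\eta\in(0,1)$. For $i\ge3$, define $t_i$ by $\phi(t_i)=\eta/(i\ln i)$, and consider the events
\begin{align*}
B_i&=\{t_i\eps_i\le1,\ \xi_i\ge1\},\\
B_i'&=\Big\{\sum_{v<i}q_v(t_i)\le\eta a_i,\ \ \tilde A_i\le\frac{2\,ia_i\ln i}{\alpha-1}\Big\}.
\end{align*}
Then $B_i'\in\cF_{i-1}$. We have $\p(B_i')\to1$, by \eqref{decomp} and Lemma~\ref{errors} with $b=i$, and by \eqref{L}. The event $B_i$ is independent of $\cF_{i-1}$, and $\p(B_i)\ge c\eta/(i\ln i)$ for large $i$. So $\sum\p(B_i)=\infty$, and
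\[
\frac{\sum_{i\le n}\mathbf 1_{B_i'}\,\p(B_i)}{\sum_{i\le n}\p(B_i)}\to1\quad\text{in }L^1.
\]
Hence $\sum_i\p(B_i\cap B_i'\mid\cF_{i-1})=\infty$ almost surely. By L\'evy's conditional Borel--Cantelli lemma, $B_i\cap B_i'$ occurs for infinitely many indices $i_1<i_2<\cdots$.

These indices are stopping times. By Lemma~\ref{errors} with exponent $2$,
\[
\p\big(|R_{i,i}(t_i)|>\eta\,\big|\,\cF_i\big)\le\frac C{\eta\ln i}.
\]
So the probability that $|R_{i,i}(t_i)|>\eta$ at $i=i_l$ tends to zero as $l\to\infty$. By Fatou's lemma, there are almost surely infinitely many $i$ for which $B_i\cap B_i'$ occurs and $|R_{i,i}(t_i)|\le\eta$. For all large such $i$, \eqref{decomp} gives
\[
\sum_{v\ne i}q_v(t_i)\le\eta a_i+\phi(t_i)A_i+\eta a_i\le\Big(2+\frac3{\alpha-1}\Big)\eta a_i.
\]
Let $n=\lceil e^{t_i}\rceil$. Then $n\ge i$, because $t_i=i^{1/\alpha+o(1)}$. We have $q_i(\ln n)\ge e^{-2}a_i$, and $q_v(\ln n)\le q_v(t_i)$ for all $v$. Therefore $q_i(\ln n)/Q(\ln n)\ge1-C\eta$, where $C$ depends only on $\alpha$. Apply Proposition~\ref{core}(c) and let $\eta\to0$. This proves the first assertion.

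For the second assertion, let $T=2^j$ and $b=b(T)$. By Lemma~\ref{errors} with exponent $2$ and the Borel--Cantelli lemma, $|R_{b,b}(2T)|\le j^{2/3}$ for all large $j$. Also $\phi(2T)A_b\sim2^{-\alpha}a_bL_b$. So \eqref{Llower} and \eqref{decomp} show that almost surely
\[
Q(2T)\ge j^{0.9}a_b\qquad\text{for all large }j.
\]
For $z\ge1$, the events $\{\psi(v/b)X_v(T)>z\}$, $v\ge1$, are independent. By the definition of $\psi$ and by \eqref{Xmom}, their probabilities sum to at most
\[
b\,\E\Big[(2X_1(T)/z)^{1/(1+\delta)}+(2X_1(T)/z)^{1/(1-\delta)}\Big]\le Cz^{-1/(1+\delta)}.
\]
With $z=j^{0.8}$, the probability that two of them occur is $O(j^{-1.6/1.1})$, which is summable. By \eqref{potter}, for all large $j$ at most one vertex has $q_v(T)>j^{0.8}a_b$. Every other vertex satisfies $q_v(t)/Q(t)\le j^{-0.1}$ for all $t\in[T,2T]$. Proposition~\ref{core}(c) now gives $\Delta_n^{(2)}/n\to0$.
\end{proof}

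\begin{proof}[Proof of Theorem~\ref{universal}]
Here $\mu$ is arbitrary, and we use only Section~\ref{model}. We show that if a vertex of linear degree were likely, then the vertices born shortly after the possible winners would have more total degree than the whole graph.

Fix $z>0$ and $\eta\in(0,1/2)$. Take $s=s_n$ and $C_\eta$ from Lemma~\ref{tight}, and let $\Omega_n=\{s\le\sigma_n\le s+C_\eta\}$. For $f\in(0,1]$ put
\[
x_v(f)=\min\{1,e^{f(s-\sigma_v)}/n\}\,\I{\sigma_v\le s},\qquad\Lambda=\sum_v\int x_v(f)\,\mu(df).
\]
Each $x_v(f)$ is $\cF_{v-1}$-measurable, and $x_v(f)$ is nonincreasing in $v$.

We first bound $\Lambda$. The variable $U_v=\xi_v^-x_v(F_v)$ lies in $[0,1]$. Its conditional mean given $\cF_{v-1}$ is $c_0\int x_v\,d\mu$, where $c_0=\E\xi_1^->0$. Since $e^{-y}\le1-y/2$ on $[0,1]$, successive conditioning and Fatou's lemma give
\[
\E\exp\Big(\frac{c_0\Lambda}2-\sum_vU_v\Big)\le1.
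\]
We have $D_v(s)\ge mnU_v$, so $\sum_vU_v\le2$ on $\Omega_n$. Hence there is $\Lambda_0=\Lambda_0(\eta)$ such that
\begin{equation}\label{Lambda}
\p(\Omega_n,\ \Lambda>\Lambda_0)\le e^{2-c_0\Lambda_0/2}\le\eta.
\end{equation}

Next let $B_v=\{\sigma_v\le s,\ D_v(s+C_\eta)>zn\}$. If $\sigma_v\le s$ then $D_v(s+C_\eta)\le me^{C_\eta}\xi_v^+e^{F_v(s-\sigma_v)}$. By Markov's inequality for $(\xi_v^+)^2$, there is $C_1=C_1(\eta,z)$ such that
\begin{equation}\label{Bv}
\p(B_v\mid\cF_{v-1})\le C_1\int x_v(f)^2\,\mu(df).
\end{equation}
Choose an integer $K\ge3$ so large that $h=(\ln K)^{-1/2}$ satisfies $3hC_1\Lambda_0\le\eta$. By Lemma~\ref{growth}, there is a deterministic $i_0$ such that the event
\[
\Omega'=\{\sigma_j-\sigma_i\le\ln(2j/i)\text{ whenever }i_0\le i\le j\le Ki\}
\]
has probability at least $1-\eta$. We claim that on $\Omega'$, for $n\ge2K/h$ and every $f$,
\begin{equation}\label{squares}
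\sum_{v\ge i_0}x_v(f)^2\le3h\sum_vx_v(f).
\end{equation}
The terms with $x_v(f)\le h$ contribute at most $h\sum_vx_v(f)$. Let $i$ be the number of $v$ with $x_v(f)>h$. If $i<i_0$ we are done. Otherwise $s-\sigma_i\ge\ln(hn)\ge\ln(2K)$. So every $j\in[i,Ki]$ is born by time $s$ and has $x_j(f)\ge hi/(2j)$. Summing over these $j$ gives
\[
\sum_vx_v(f)\ge\frac{hi\ln K}2=\frac i{2h}.
\]
The terms with $x_v(f)>h$ therefore contribute at most $i\le2h\sum_vx_v(f)$. This proves \eqref{squares}.

By \eqref{Bv} and \eqref{squares}, on $\Omega'\cap\{\Lambda\le\Lambda_0\}$ we have $\sum_{v\ge i_0}\p(B_v\mid\cF_{v-1})\le\eta$. Stop this sum just before it exceeds $\eta$. The expected number of events $B_v$, $v\ge i_0$, which occur up to that point is at most $\eta$. So
\begin{equation}\label{union}
\p\Big(\Omega',\ \Lambda\le\Lambda_0,\ \bigcup_{v\ge i_0}B_v\Big)\le\eta.
\end{equation}

Two kinds of vertices remain. Those with $v<i_0$ have degree $o(n)$, by Lemma~\ref{growth}. On $\Omega_n$, those with $\sigma_v>s$ have degree at most $me^{C_\eta}\max_{v\le n}\xi_v^+$, which is almost surely $o(n)$. Combining Lemma~\ref{tight}, \eqref{Lambda}, \eqref{union} and the bound on $\p(\Omega')$, we obtain $\limsup_n\p(\Delta_n>zn)\le5\eta$. As $\eta$ was arbitrary, the theorem follows.
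\end{proof}

\end{document}
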